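\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pj}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fc}{\mathfrak c}
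\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}

\title{Shifted \(K\)-stability at finite places and the modular height of cscK manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that the threshold detecting constant and positive scalar curvature K\"ahler metrics on a polarized manifold over a number field is the optimal coercivity slope of the \(K\)-energy at every \(p\)-adic place. It follows that a cscK manifold with finite automorphism group has finite modular height in the sense of Odaka, and that almost all of its reductions are uniformly \(K\)-stable.
\end{abstract}

\maketitle

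\section{Introduction}

\subsection{Constant scalar curvature K\"ahler metrics and modular heights}

Let \((X,L)\) be a polarized manifold of dimension \(n\), and put
\[
V:=L^n,\qquad s:=-nK_X\cdot L^{n-1}/V .
\]
When \(\Aut(X,L)\) is finite, \(2\pi c_1(L)\) contains a constant scalar curvature K\"ahler (cscK) metric exactly when the Mabuchi \(K\)-energy is coercive \cite{BDL20,CC21}. After work of Li \cite{Li22}, Boucksom--Jonsson \cite{BJ25} and Darvas--Zhang \cite{DZ25}, Trusiani \cite{Tru26} proved that this is equivalent to uniform \(K\)-stability.

Suppose that \((X,L)\) is defined over a number field \(F\). Consider a normal polarized model \((\cY,\cM)\) over the integers of a finite extension \(F'\), with positively curved metrics at the infinite places. Generalizing the Faltings height, Odaka \cite{Oda18} attached to it the \emph{modular height}, or \emph{Arakelov \(K\)-energy}. Up to normalization it is
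\[
h_K:=\frac{1}{[F':\Q]\,V}\Bigl(\overline K_{\cY/\cO_{F'}}\cdot\overline{\cM}^{\,n}+\frac{s}{n+1}\,\overline{\cM}^{\,n+1}\Bigr),
\]
where the canonical class is metrized by the K\"ahler volume form. Its variation is a sum of local terms: the Mabuchi functional at an infinite place, and an intersection number of Donaldson--Futaki type at a finite place. Odaka's \emph{arithmetic Yau--Tian--Donaldson conjecture} \cite{Oda18,HO22} predicts that \(h_K\) is minimized by cscK metrics at infinity together with \(K\)-semistable reductions at the finite places. Two questions underlie this prediction for a given cscK manifold.
\begin{enumerate}[label=\textup{(Q\arabic*)}]
\item Is \(h_K\) bounded below over all models and all \(F'\), so that \((X,L)\) has a finite intrinsic height?
\item At almost all primes, is the reduction \(K\)-stable, and does the smooth model minimize the local term?
\end{enumerate}

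The closest earlier work is that of Odaka \cite{Oda18} and Hattori--Odaka \cite{HO22}. They proved minimization for several classes of varieties, starting from a model whose reductions are assumed to be of a suitable minimal type. Andreasson--Berman \cite{AB24} studied the heights of toric Fano varieties. In residue characteristic zero, related results on degenerations and families are due to Blum--Xu \cite{BX19}, Blum--Liu \cite{BL22} and Frey \cite{Fre26} for Fano varieties, and to Dervan--Reboulet \cite{DR24} and Dervan \cite{Der25} for general polarizations. These do not apply at a \(p\)-adic place. To our knowledge, (Q1) and (Q2) were open even for K\"ahler--Einstein Fano manifolds with finite automorphism group.

\subsection{Positive scalar curvature and the shifted threshold}

Sha \cite{Sha26} studied the Mabuchi functional \(M\) after a shift by Aubin's functional \(J\), and the resulting threshold
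\[
\sigma=\sigma(X,L):=s+\inf_{J(\cT)>0}\frac{\DF(\cT)}{J(\cT)},
\]
where \(\cT\) runs over normal ample test configurations. For \(s>0\), he showed that \(2\pi c_1(L)\) contains a positive scalar curvature (PSC) K\"ahler metric if and only if \(\sigma>0\), while uniform \(K\)-stability is the condition \(\sigma>s\). We use the mechanism behind his result. Every strict level \(q<\sigma\) gives a coercive functional \(M+sJ-qJ\), and its coercivity survives the quantization of the entropy introduced by Darvas--Zhang. The gap between \(q\) and \(\sigma\) then pays for any error of size \(\varepsilon J\). We shall see that passing from the complex place to a \(p\)-adic place costs only such an error.

\subsection{Main results}

Let \(\fp\) be a prime of \(F\). For a normal polarized model of \((X,L)\) over a finite extension of \(F_\fp\), let \(M\) be the local term of \(h_K\) and let \(J\geq0\) be the analogue of Aubin's functional. Both are taken relative to a fixed global model; see \S\ref{subsec:models}. We write \((X_\fp,L_\fp)\) for the geometric reduction of the global model, which is smooth for almost all \(\fp\).

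\begin{theorem}\label{thm:main}
Let \((X,L)\) be a polarized manifold over a number field \(F\), and let \(q<\sigma\).
\begin{enumerate}
\item There are constants \(c_\fp\geq0\), equal to zero for almost all \(\fp\), such that
\[
M+sJ\geq qJ-c_\fp
\]
for every model over every finite extension of \(F_\fp\).
\item For almost all \(\fp\), every normal ample test configuration for \((X_\fp,L_\fp)\) satisfies \(\DF+sJ\geq qJ\).
\end{enumerate}
\end{theorem}

No assumption is made on the reduction at \(\fp\) in (i). Define the \emph{\(\fp\)-adic threshold} \(\sigma_\fp\) as the supremum of those \(q\) for which \(M+sJ-qJ\) is bounded below on models over finite extensions of \(F_\fp\). Our second result says that it does not depend on the place.

\begin{theorem}\label{thm:threshold}
For every prime \(\fp\), one has \(\sigma_\fp=\sigma\). Moreover, \(\sigma(X_\fp,L_\fp)\to\sigma\) as the norm of \(\fp\) tends to infinity.
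\end{theorem}

This answers (Q1) and (Q2) when the automorphism group is finite. It also shows that a single prime detects the existence of metrics.

\begin{corollary}\label{cor:main}
Let \((X,L)\) be as above.
\begin{enumerate}
\item The class \(2\pi c_1(L)\) contains a cscK metric and \(\Aut(X,L)\) is finite if and only if \(\sigma_\fp>s\) for one, equivalently every, prime \(\fp\).
\item In that case \(h_K\) is bounded below over all metrized models over all finite extensions of \(F\). For almost all \(\fp\), the reduction \((X_\fp,L_\fp)\) is uniformly \(K\)-stable, and the smooth model is the unique minimizer of the local term, up to adding a multiple of the special fibre to the polarization.
\item If \(s>0\), then \(2\pi c_1(L)\) contains a PSC K\"ahler metric if and only if \(\sigma_\fp>0\) for one, equivalently every, prime \(\fp\).
\end{enumerate}
\end{corollary}

\begin{table}[htbp]
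\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}llll@{}}
\toprule
Range of \(\sigma\) & Over \(\C\) & \(M\) at each prime & \(\inf h_K\)\\
\midrule
\(\sigma>s\) & A unique cscK metric & Coercive & Finite\\
\(\sigma=s\) & \(K\)-semistable & \(M+\varepsilon J\) bounded below for all \(\varepsilon>0\) & Not decided here\\
\(\sigma<s\) & \(K\)-unstable & Unbounded below & \(-\infty\)\\
\bottomrule
\end{tabular}
\caption{The arithmetic content of the threshold.}
\end{table}

We do not prove the whole of Odaka's conjecture. We do not claim that the infimum is attained at the finitely many exceptional primes, or that an arbitrary model with \(K\)-semistable reduction is a minimizer. Corollary \ref{cor:main}(ii) does not cover positive-dimensional automorphism groups.

\subsection{Method of proof}

We first turn the quantized coercivity into the finiteness of one integral over \(X^N\times\Pj^{d^2-1}\). The integrand comes from Berman's partition function \cite{Ber18}, and the second factor parametrizes the Fubini--Study metrics of one fixed degree. Finiteness is a condition on one log resolution over \(F\), so it gives an inequality at every prime. Integrating over the second factor causes a loss that is independent of \(N\), and hence negligible for large \(N\).

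It remains to approximate an arbitrary \(p\)-adic model by a Fubini--Study metric of the fixed degree. Over \(\C\) this is Demailly's regularization \cite{Dem92}, whose non-Archimedean form is used in \cite{BBJ21,BL22}. We replace it by an extension lemma of Ohsawa--Takegoshi type, deduced from Bhatt's vanishing theorem \cite{Bha20}.

\section{Preliminaries}

\subsection{The complex place}

Fix an embedding \(F\subset\C\) and a Hermitian metric on \(L\) with curvature \(\omega>0\). For a K\"ahler potential \(u\), write \(\MA(u)=\omega_u^n/\int\omega^n\) and \(dV=\MA(0)\). Let \(E\) be the normalized Aubin--Yau energy and put
\[
R(u):=-\frac{1}{\int\omega^n}\sum_{i=0}^{n-1}\int u\,\Ric(\omega)\wedge\omega_u^i\wedge\omega^{n-1-i}.
\]
Then \(M=H+R+sE\), where \(H\) is the entropy of \(\MA(u)\) relative to \(dV\). We take \(J:=\sup-E\), which differs from Aubin's functional by a bounded amount.

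\begin{proposition}\label{prop:quantized}
Let \(q<\sigma\). Then \(M+(s-q)J\) is bounded below. Moreover, there are \(\beta\in\Q_{>0}\) and \(C\) with the following property. If \(\sup u=0\) and \(u^\beta\) solves \(\MA(u^\beta)=e^{\beta(u^\beta-u)}dV\), then
\begin{equation}\label{eq:Phi}
E(u^\beta)\geq\Phi(u)-C,\qquad \Phi:=E-\beta^{-1}(qE+R).
\end{equation}
\end{proposition}

\begin{proof}
By \cite[\S1.4 and Proposition 4.6]{Sha26}, which rest on \cite{BJ25,Tru26}, the functional \(M+(s-q)J\) is coercive. By \cite[Proposition 3.2]{Sha26}, it remains coercive for all large \(\beta\) when \(H(u)\) is replaced by the quantized entropy \(\beta(E(u^\beta)-E(u))\) of \cite{DZ25}. As \(J(u)=-E(u)\), this gives \eqref{eq:Phi}.

The standing hypothesis \(s>0\) of \cite{Sha26} is not needed for these two steps. The second is proved there for an arbitrary real shift. In the first, the destabilizing ray is extracted on the slice \(\sup u=0\). There \(J=-E\) is affine along geodesics issuing from \(0\), so only the convexity of \(M\) is used.
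\end{proof}

\subsection{Models at a finite place}\label{subsec:models}

Replacing \(L\) by a multiple only rescales \(s\), \(\sigma\) and \(J\). Replacing \(F\) by a finite extension is harmless, by the base change property below. We may therefore fix a normal projective model \(\cX\) over \(\cO_F\) with geometrically reduced fibres, a very ample \(\cL\) extending \(L\), and a line bundle \(\cK\) extending \(K_X\). To obtain it, blow up a vertical ideal to extend \(K_X\), and apply the reduced fibre theorem \cite{BLR95}. We may assume that positive multiples of \(\cL\) have no higher cohomology. By the principal ideal theorem, we may also assume that the projective \(\cO_F\)-modules occurring below are free. Put \(\Lambda_k:=H^0(\cX,k\cL)\), and fix \(a\) with \(a\cL\pm\cK\) ample.

Let \(\fp\) lie over \(p\). We treat two kinds of complete discretely valued fields \((K,v)\) at the same time.
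\begin{itemize}
\item \emph{Arithmetic case:} \(K\) is finite over the completed maximal unramified extension of \(F_\fp\), and \(v(p)=1\).
\item \emph{Geometric case:} \(K\) is finite over \(\kappa((t))\), where \(\kappa\) is an algebraically closed extension of \(\cO_F/\fp\), and \(v(t)=1\).
\end{itemize}
Let \(O\) be the valuation ring and \(\pi\) a uniformizer. We still write \(\Lambda_k\) for \(\Lambda_k\otimes O\).

\smallskip
\noindent\emph{Convention.} The letter \(c\) denotes a nonnegative constant that vanishes for almost all \(\fp\). It may depend on \(\fp\) and on globally chosen parameters, but never on \(K\) or on a model. In the geometric case we discard finitely many primes, so that \(\cX\) is smooth at \(\fp\), \(\cK\) is its canonical bundle there, and \(c=0\).
\smallskip

A \emph{model} consists of a projective morphism \(\cY\to\cX_O\), with \(\cY\) normal and flat and \(\cY_K=X_K\), and a vertical \(\Q\)-Cartier divisor \(D\) such that \(\cL+D\) is semiample. Every normal ample model pulls back to one of this form. The associated function \(\psi\), on \(X(\overline K)\) and on valuations extending \(v\), is the valuation of a local equation of \(D\). Multiplying all intersection numbers by \(v(\pi)\), we set
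\begin{gather*}
E(\psi):=\frac{1}{(n+1)V}\sum_{i=0}^nD\cdot(\cL+D)^i\cdot\cL^{n-i},\qquad
R(\psi):=\frac1V\sum_{i=0}^{n-1}D\cdot\cK\cdot(\cL+D)^i\cdot\cL^{n-1-i},\\
H(\psi):=\frac1V(K_{\cY/O}-\cK)\cdot(\cL+D)^n,\qquad M:=H+R+sE,\qquad J:=\sup\psi-E .
\end{gather*}
The functionals \(M\) and \(J\) are invariant under adding constants to \(\psi\). For a normal test configuration, base changed to \(\kappa[[t]]\), they are \(\DF\) and \(J\) in the normalization of \cite{BHJ17}.

Normalized base change preserves \(E\), \(R\) and \(J\). It does not increase \(H\), since normalization multiplies the dualizing sheaf by the conductor. After a finite extension the special fibre becomes reduced \cite{BLR95}, and we then call the model \emph{reduced}. A reduced model stays normal under further base change.

Let \(E_i\) be the components of the special fibre of a reduced model, and \(w_i\) the corresponding valuations extending \(v\). Let \(U_i\) be the smooth locus of \(\cY/O\) with the other components removed. Let \(A_i\) be \(v(\pi)\) times the coefficient of \(E_i\) in \(K_{\cY/O}-\cK\). Then
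\[
H(\psi)=\int A\,d\mu_\psi,\qquad \mu_\psi:=V^{-1}\sum_i\deg\bigl((\cL+D)^n|_{E_i}\bigr)\,\delta_{w_i},
\]
and \(\mu_\psi\) is a probability measure. Since \(X\) is smooth, the image of \(\Omega^n_{\cX}\) in \(\cK\otimes F\) contains a fixed nonzero multiple of \(\cK\). Consequently
\begin{equation}\label{eq:A}
A_i\geq-c\quad\text{for all }i,\qquad A_i\leq c\quad\text{if \(E_i\) is not exceptional over }\cX_O .
\end{equation}

\begin{lemma}\label{lem:energy}
For any two model functions, \(E(\chi)\leq E(\psi)+\int(\chi-\psi)\,d\mu_\psi\). If \(\psi\leq\varphi\leq0\), \(j:=-E(\psi)\) and \(\delta:=\int(\varphi-\psi)\,d\mu_\psi\), then
\begin{gather*}
\int(-\psi)\,d\mu_\psi\leq(n+1)j,\qquad |R(\psi)|\leq Cj,\\
0\leq E(\varphi)-E(\psi)\leq\delta,\qquad |R(\varphi)-R(\psi)|\leq C\bigl(\delta+\sqrt{\delta j}\bigr),
\end{gather*}
where \(C\) depends only on \(n\) and \(a\).
\end{lemma}

\begin{proof}
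Let \(\mu(\psi_1,\dots,\psi_n)\) denote the mixed measures. For an \((n-1)\)-tuple \(\Theta\) of model functions, the form \(\|Z\|_\Theta^2:=-Z^2\cdot\Theta/V\) on vertical divisors is positive semidefinite, by the local Hodge index theorem \cite{YZ17}. For \(Z=\chi-\psi\) one has
\begin{equation}\label{eq:hodge}
\int Z\,d\mu(\psi,\Theta)-\int Z\,d\mu(\chi,\Theta)=\|Z\|_\Theta^2\geq0 .
\end{equation}
The difference \(E(\chi)-E(\psi)\) is the average of the integrals of \(Z\) against the \(n+1\) mixed measures of \(\chi\) and \(\psi\). This gives the first assertion and the bounds on \(E(\varphi)-E(\psi)\).

The mixed energy of \(n+1\) functions is increasing in each of them. Hence \(\int(-\psi)\,d\mu\leq(n+1)j\) for every mixed measure \(\mu\) of \(0,\varphi,\psi\). Since \(a\cL\pm\cK\) is ample, this also bounds \(R(\psi)\).

Now let \(Z=\varphi-\psi\geq0\), and let \(\Theta\) consist of copies of \(\varphi\) and \(\psi\). By \eqref{eq:hodge}, both \(\int Z\,d\mu(\psi,\Theta)\) and \(\|Z\|_\Theta^2\) are at most \(\delta\). Also \(\|\psi\|_\Theta^2\leq(n+1)j\). The Cauchy--Schwarz inequality gives
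\[
\int Z\,d\mu(0,\Theta)\leq\delta+\sqrt{(n+1)\delta j}.
\]
Finally, \(R(\varphi)-R(\psi)\) is a sum of \(n\) terms \(Z\cdot\cK\cdot\Theta/V\), each bounded in absolute value by \(a\int Z\,d\mu(0,\Theta)\).
\end{proof}

\subsection{Lattices and resultants}

For a section \(S\) of \(kL\), write \(\log|S|:=-v(S)\), computed in local trivializations of \(\cL\). A lattice \(\Lambda=g\Lambda_k\) in \(H^0(X_K,kL)\) defines
\[
\varphi_\Lambda=\varphi_g:=\frac1k\max_{S\in\Lambda}\log|S|,\qquad
\vol(\Lambda):=-\frac{v(\det g)}{k\,h^0(kL)} .
\]
Let \(\|\Lambda\|\) be the difference between the largest and smallest valuations of the elementary divisors of \(g\). We call \(\Lambda\), or \(g\), \emph{primitive} if the smallest is zero. As \(\cX_O\) is normal with reduced special fibre, this means \(\sup\varphi_\Lambda=0\). Over \(\C\) we put \(\varphi_g:=k^{-1}\log\sum_i|gS_i|^2\), where \((S_i)\) is a fixed basis of \(\Lambda_k\).

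\begin{lemma}\label{lem:res}
Fix \(k\).
\begin{enumerate}
\item Each of \(E(\varphi_g)\) and \(R(\varphi_g)\) has the form \(-\sum_ib_i\,v(P_i(g))\) over \(K\), and \(\sum_ib_i\log\|P_i(g)\|^2+O(1)\) over \(\C\). Here the \(b_i\) are rational, the \(P_i\) are vectors of homogeneous polynomials over \(\cO_F\), and the same data serve at all places.
\item If \(\Lambda\subset\Lambda_k\), then the base ideal of \(\Lambda\) contains an element of \(O\) of valuation \(-(n+1)Vk^{n+1}E(\varphi_\Lambda)\).
\end{enumerate}
\end{lemma}

\begin{proof}
For very ample \(\cN_0,\dots,\cN_n\) on \(\cX\), let \(\Res(\tau_0,\dots,\tau_n)\) be the resultant of sections \(\tau_i\) of \(\cN_i\). It is their symbol in the Deligne pairing, written in a basis of that pairing. Give each \(\cN_i\) the Fubini--Study metric defined by a matrix \(g_i\). Over \(K\), general elements of the lattices have no common zero on the corresponding model, so their symbol generates its Deligne pairing. The mixed energy is therefore minus the Gauss valuation of the polynomial \(\Res(g_0\,\cdot,\dots,g_n\,\cdot)\). Over \(\C\) it is, up to a constant, twice the logarithmic Mahler measure of this polynomial over a product of spheres \cite[\S4.3]{BGS94}. That measure differs from the logarithm of the norm by \(O(1)\).

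For \(E\), take all \(\cN_i=k\cL\) and \(g_i=g\). For \(R\), replace \(\cN_0\) by two fixed very ample bundles with difference \(\cK\), take \(g_0=1\), and subtract. This proves (i).

The incidence scheme \(\{\tau_0(x)=\dots=\tau_n(x)=0\}\) is a vector bundle over \(\cX_O\), so it is reduced and flat. Since \(\Res\) vanishes on its generic fibre, \(\Res\) lies in its ideal. Specializing to general \(\tau_i\in\Lambda\) proves (ii).
\end{proof}

\section{From the complex place to the finite places}

\subsection{Transfer of bounds and of integrability}

Let \(\cW\) be flat and projective over \(\cO_F\), with smooth geometrically connected generic fibre \(W\). Fix a line bundle \(\cK_\cW\) extending \(K_W\), nonzero ideals \(\fc_i\subset\cO_\cW\), and finitely many real numbers \(a_i\). The function \(G=\prod_i|\fc_i|^{2a_i}\) on \(W(\C)\) is well defined up to a bounded factor.

\begin{lemma}\label{lem:transfer}
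\leavevmode
\begin{enumerate}
\item If \(G\) is bounded, then \(\sum_i a_iv(\fc_i(z))\geq-c\) for every \(z\in\cW(O)\) whose generic point avoids the zero loci of the \(\fc_i\).
\item Suppose that \(G\) is integrable. Let \(U\) be a smooth \(O\)-scheme with irreducible special fibre, and let \(U\to\cW_O\) be an open immersion on generic fibres. Let \(w\) be the valuation of the special fibre of \(U\), extending \(v\). Let \(A(U)\) be the value of \(w\) on a local generator of \(\cK_\cW\), viewed as a section of \(\omega_{U/O}\). Then
\[
A(U)+\sum_ia_iw(\fc_i)\geq-c .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take a log resolution \(W'\to W\) of the \(\fc_i\) over \(F\). Cover \(W'\) by finitely many affine charts with \'etale coordinates \(y_b\), on which the ideals and the Jacobian are monomials:
\[
\fc_i=\Bigl(\prod_b y_b^{m_{ib}}\Bigr),\qquad \mathrm{Jac}=\text{unit}\cdot\prod_b y_b^{k_b}.
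\]
Coordinates without zeros on the chart are given exponent zero. Put \(e_b:=\sum_ia_im_{ib}\). Boundedness of \(G\) gives \(e_b\geq0\), and integrability gives \(e_b+k_b+1>0\).

We use the standard boundedness property of projective varieties \cite[Chapter 2]{BG06}. Every point of \(W'\) with values in a valued extension of \(K\) lies in a chart on which a fixed set of generators of the coordinate ring has valuation at least \(-c\). At such a point, valuations computed in the chart and on \(\cW\) differ by at most \(c\). For almost all \(\fp\) the charts extend to an open cover of a smooth proper model of \(W'\). This is why the constants vanish for those primes, and why the argument applies in the geometric case.

In (i), the sum is thus at least \(\sum_b e_bv(y_b)-c\geq-c\). In (ii), each \(y_b\) is an element of \(K\) times a unit at the generic point of the special fibre of \(U\). Hence the relative form \(dy_b/y_b\) is regular there, and \(w(\bigwedge_b dy_b)\geq\sum_b w(y_b)\). It follows that
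\[
A(U)+\sum_ia_iw(\fc_i)\geq\sum_b(e_b+k_b+1)\,w(y_b)-c\geq-c. \qedhere
\]
\end{proof}

The complex estimate in the next proof is the one Donaldson used in \cite{Don05}.

\begin{proposition}\label{prop:chow}
Let \(\varepsilon>0\). For all large \(k\), every lattice \(\Gamma\subset H^0(X_K,kL)\) satisfies
\[
E(\varphi_\Gamma)\geq\vol(\Gamma)-\varepsilon\|\Gamma\|/k-c .
\]
\end{proposition}

\begin{proof}
Put \(N=h^0(kL)\). Over \(\C\), let \((T_i)\) be any orthonormal basis of \(H^0(X,kL)\) for \(L^2(dV)\), and set \(u_t=k^{-1}\log\sum_ie^{t\lambda_i}|T_i|^2\). This is a subgeodesic, so \(E(u_t)\) is convex in \(t\). Its derivative at \(0\) is
\[
\frac1k\sum_i\lambda_i\int\frac{|T_i|^2}{\sum_l|T_l|^2}\MA(u_0).
\]
By the Bergman kernel expansion \cite{Zel98}, each integral is \((1+o(1))/N\) as \(k\to\infty\), uniformly in the basis. For large \(k\) we obtain
\[
E(u_1)\geq E(u_0)+\frac1{kN}\sum_i\lambda_i-\frac{\varepsilon}{k}\max_i|\lambda_i| .
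\]
By the singular value decomposition, for \(\|g\|=1\) this gives
\[
E(\varphi_g)\geq\frac1{kN}\log|\det g|^2-\frac\varepsilon k\log\frac{\|\operatorname{adj}g\|^2}{|\det g|^2}-C_k .
\]
Apply Lemmas \ref{lem:res}(i) and \ref{lem:transfer}(i) on \(\Pj(\End\Lambda_k)\). For primitive \(g\) we have \(v(\det g)-v(\operatorname{adj}g)=\|g\Lambda_k\|\), so the claim holds for primitive lattices. Rescaling \(\Gamma\) changes both sides equally.
\end{proof}

\subsection{The partition function}

Fix \(q<\sigma\), and let \(\beta\) and \(\Phi\) be as in Proposition \ref{prop:quantized}. We define \(\Phi\) on model functions by the same formula.

\begin{proposition}\label{prop:partition}
Fix \(r\geq1\) and \(\varepsilon>0\). The following holds for all large \(k\). Let \(\cY\) be a reduced model, let \(g\in\mathrm{GL}(H^0(X_K,rL))\) be primitive, and put
\[
f_i:=\varphi_g(w_i)+A_i/\beta .
\]
Assume that every \(kf_i\) lies in \(v(K^\times)\). Then the lattice
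\[
\Gamma:=\bigl\{S\in H^0(X_K,kL):\ \log|S|(w_i)\leq kf_i\ \text{ for all }i\bigr\}
\]
satisfies \(\vol(\Gamma)\geq\Phi(\varphi_g)-\varepsilon\,v(\det g)-c\).
\end{proposition}

\begin{proof}
Put \(d=h^0(rL)\) and \(N=h^0(kL)\). Let \(\Delta(x_1,\dots,x_N)=\det(S_i(x_l))\), where \((S_i)\) is the basis of \(\Lambda_k\).

\emph{Step 1: the complex estimate.} For a K\"ahler potential \(u\) and \(k>\beta\), let
\[
Z(u):=\int_{X^N}|\Delta|^{2\beta/k}\,e^{-\beta\sum_lu(x_l)}\,dV^{\otimes N}.
\]
The maximum principle gives \(\inf u\leq u^\beta\leq\sup u\), hence \(\MA(u^\beta)\leq e^{\beta\osc u}dV\). Using the equation for \(u^\beta\) and Jensen's inequality, we find
\[
Z(u)=\int\bigl(|\Delta|^2e^{-k\sum_l u^\beta(x_l)}\bigr)^{\beta/k}\MA(u^\beta)^{\otimes N}
\leq\Bigl(N!\,e^{N\beta\osc u}\det\mathrm{Gram}(u^\beta)\Bigr)^{\beta/k}.
\]
Here \(\mathrm{Gram}(u')\) is the Gram matrix of \((S_i)\) for the measure \(e^{-ku'}dV\). Set
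\[
E_k(u'):=-\frac1{kN}\log\frac{\det\mathrm{Gram}(u')}{\det\mathrm{Gram}(0)} .
\]
We use an inequality of K.~Zhang \cite[Proposition 3.1]{Zha24}: given \(\eta\in(0,1)\), for all large \(k\) one has \(E(u')\leq E_k((1-\eta)u')\) for every K\"ahler potential with \(\sup u'=0\). As \(E_k\) is increasing and commutes with adding constants, \(E_k(u')\geq E(u')-\eta\osc u'\) for all \(u'\). Therefore
\[
\frac1{N\beta}\log Z(u)\leq-E(u^\beta)+(\eta+\beta/k)\osc u+C_k .
\]
Now take \(u=\varphi_g\) at level \(r\), with \(\|g\|=1\). Then \(\sup u=O(1)\) and \(\osc u\leq-\log|\det g|^2+O(1)\). Choose \(\eta=\varepsilon/4\) and \(k\geq4\beta/\varepsilon\). By \eqref{eq:Phi},
\[
Z(\varphi_g)\,e^{N\beta\Phi(\varphi_g)}\,|\det g|^{N\beta\varepsilon}\leq C_k'
\]
uniformly in \(g\). Consequently the function
\[
G:=|\Delta|^{2\beta/k}\,e^{-\beta\sum_l\varphi_g(x_l)}\,e^{N\beta\Phi(\varphi_g)}\,|\det g|^{N\beta\varepsilon}
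\]
is integrable on the complex points of \(\cW:=\cX^N\times\Pj(\End\Lambda_r)\). By Lemma \ref{lem:res}(i), it has the form required in Lemma \ref{lem:transfer}.

\emph{Step 2: transfer.} Return to the primitive matrix \(g\) over \(O\), and select an entry that is a unit. Let \(y\) range over the affine space \(\mathbb A_O^{d^2-1}\) of matrices whose selected entry is zero. Map this space to \(\Pj(\End\Lambda_r)\) by
\[
y\longmapsto g+(\det g)\,y=g\bigl(1+(\operatorname{adj}g)\,y\bigr).
\]
The Jacobian has valuation \((d^2-1)v(\det g)\). The second factor is the identity at \(y=0\), so it is invertible at the generic point of the special fibre. The lattice at that point is thus the base change of \(g\Lambda_r\), and all the invariants of \(g\) in \(G\) keep their values.

Given indices \(i_1,\dots,i_N\), apply Lemma \ref{lem:transfer}(ii) to
\[
U=U_{i_1}\times_O\dots\times_OU_{i_N}\times_O\mathbb A_O^{d^2-1},
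\]
for which \(A(U)=\sum_lA_{i_l}+(d^2-1)v(\det g)\). Dividing by \(N\beta\), we get
\begin{equation}\label{eq:det}
\frac{w(\Delta)}{kN}+\frac1N\sum_lf_{i_l}\geq\Phi(\varphi_g)-\Bigl(\frac\varepsilon2+\frac{d^2}{N\beta}\Bigr)v(\det g)-c .
\end{equation}
Since \(d\) is fixed, we may take \(k\) so large that \(d^2/(N\beta)\leq\varepsilon/2\).

\emph{Step 3: Fekete points} (compare \cite{BE21}). The residue field is algebraically closed, so Hensel's lemma gives \(w_i(S)=\min_{x\in U_i(O)}v(S(x))\). The same holds for \(w(\Delta)\) on the product. Choose indices \(i_l\) and points \(x_l\in U_{i_l}(O)\) minimizing
\[
v(\Delta(x_1,\dots,x_N))+k\sum_lf_{i_l}.
\]
Trivialize \(\cL\) along each \(x_l\), and form the Lagrange sections
\[
T_l(x):=\Delta(x_1,\dots,x_{l-1},x,x_{l+1},\dots,x_N)/\Delta(x_1,\dots,x_N).
\]
Minimality gives \(w_i(T_l)\geq kf_{i_l}-kf_i\) for all \(i\). Thus \(\varpi_l^{-1}T_l\in\Gamma\), where \(v(\varpi_l)=kf_{i_l}\). The matrix of the \(T_l\) in the basis \((S_i)\) is inverse to the evaluation matrix. Hence the lattice spanned by the \(\varpi_l^{-1}T_l\) has volume equal to the left side of \eqref{eq:det}. As \(\Gamma\) contains this lattice, the proof is complete.
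\end{proof}

\section{The \(K\)-energy at a finite place}

\subsection{Extension from a point}

Let \(\cY^+\) be the absolute integral closure of an integral scheme \(\cY\), proper and flat over \(O\) and of dimension \(n+1\). Write \(H^i_\pi\) for the cohomology of \(R\Gamma_{(\pi)}R\Gamma\). Bhatt's vanishing theorem \cite{Bha20}, in the form given in \cite[\S3]{BMP23}, states that
\begin{equation}\label{eq:bhatt}
H^i_\pi(\cY^+,\cN^{-1})=0\qquad(i\leq n)
\end{equation}
for every big and semiample line bundle \(\cN\). In equal characteristic \(p\) this goes back to Hochster--Huneke \cite{HH92}. It applies equally to \(\Q\)-Cartier divisors, which become Cartier on a finite cover.

The next lemma is modelled on the lifting theorems of \cite[\S7]{BMP23}. It requires no regularity of the model.

\begin{lemma}\label{lem:OT}
Let \(\cY\to\cX_O\) be a model. Let \(\cM\) be a big and semiample \(\Q\)-Cartier Weil divisor on \(\cY\), Cartier on \(X_K\). Suppose that \(\tau_1,\dots,\tau_n\in H^0(\cY,\cL)\) vanish at \(x\in X(K)\), and that \(d\tau(x):=d\tau_1\wedge\dots\wedge d\tau_n(x)\neq0\). Then there is
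\[
S\in H^0(\cY,K_{\cY/O}+\cM+n\cL)
\]
such that \(S(x)/d\tau(x)\) has norm at least \(1\) for the model metric of \(\cM\).
\end{lemma}

\begin{proof}
Let \(\cF=\cO_\cY(-\cM)\). Let \(\cC\) be the Koszul complex of the \(\tau_i\) tensored with \(\cF\), placed in degrees \(-n,\dots,0\). Define \(\cF^+\) and \(\cC^+\) on \(\cY^+\) in the same way, using the pullback of \(\cM\). Projection to degree \(-n\) gives
\[
\partial:H^1_\pi(\cC)\longrightarrow H^{n+1}_\pi(\cF\otimes\cL^{-n}),
\]
and a corresponding map \(\partial^+\). By \eqref{eq:bhatt}, we have \(H_\pi^{1+i}(\cF^+\otimes\cL^{-i})=0\) for \(0\leq i\leq n-1\). Hence \(\partial^+\) is injective.

Choose \(\xi\) in the fibre \(\cF_K|_x\) with \(1<\|\xi\|\leq|\pi|^{-1}\). Since \(x\) is an isolated simple zero, the skyscraper sheaf \(\cF_K|_x\) is a direct summand of \(\cC_K\) in the derived category. Thus \(\xi\) defines a class in \(H^0(\cC_K)\). Let \(\alpha\in H^1_\pi(\cC)\) be its boundary.

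Lift \(x\) to a point \(x^+\) of \(\cY^+\) with values in the integral closure of \(O\) in \(\overline K\). Restriction to \(x^+\) sends \(\alpha\) to the class of \(\xi\) in \((x^{+*}\cF^+\otimes K)/x^{+*}\cF^+\). This class is nonzero because \(\|\xi\|>1\). So the image of \(\alpha\) in \(H^1_\pi(\cC^+)\) is nonzero, and the injectivity of \(\partial^+\) implies \(\partial\alpha\neq0\).

Let \(\gamma\in H^n(X_K,\cF\otimes\cL^{-n})\) be the image of \(\xi\) under the projection to degree \(-n\). Its boundary is \(\partial\alpha\), so \(\gamma\) does not come from \(H^n(\cY,\cF\otimes\cL^{-n})\). Relative duality gives
\[
\Hom_O\bigl(H^n(\cY,\cF\otimes\cL^{-n}),O\bigr)=H^0(\cY,K_{\cY/O}+\cM+n\cL).
\]
Hence some \(S\) in the right side has \(\langle S,\gamma\rangle\notin O\). By the residue formula, \(\langle S,\gamma\rangle=\pm\,\xi\cdot S(x)/d\tau(x)\). This has absolute value at least \(|\pi|^{-1}\geq\|\xi\|\), as required.
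\end{proof}

Fix \(m_0\) such that \(\cN:=(m_0-n)\cL-\cK\) is ample.

\begin{proposition}\label{prop:approx}
Let \(m\geq1\) and \(r=m+m_0\). Consider a reduced model with \(\sup\psi=0\) and all \(\psi(w_i)\in v(K^\times)\). There is a primitive lattice \(\Lambda\subset\Lambda_r\) such that \(\varphi=\varphi_\Lambda\) satisfies
\[
\psi-c\leq\varphi\leq0,\qquad \varphi(w_i)\leq\frac{m\psi(w_i)+A_i}{r}+c,\qquad
\|\Lambda\|\leq(n+1)Vr^{n+1}J(\psi)+c .
\]
\end{proposition}

\begin{proof}
The divisor \(\cM:=m(\cL+D)+\cN\) is integral, big and semiample. Consider first
\[
\Lambda:=H^0(\cY,K_{\cY/O}+\cM+n\cL)=\bigl\{S\in H^0(X_K,rL):\log|S|(w_i)\leq m\psi(w_i)+A_i\ \text{ for all }i\bigr\}.
\]
Its formation commutes with extension of \(K\), since the model is reduced.

Let \(x\in X(\overline K)\), and extend \(K\) so that \(x\) is rational. The forms \(d\tau(x)\), for sections \(\tau_i\in\Lambda_1\) vanishing at \(x\), generate the image of \(x^*\Omega^n_\cX\otimes\cL^n\), because \(\cL\) is very ample. As in \eqref{eq:A}, we can therefore arrange that \(v(d\tau(x))\leq c\) in \(\cK+n\cL\). Lemma \ref{lem:OT} gives \(S\in\Lambda\) with \(\log|S|(x)\geq m\psi(x)-c\). Thus
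\[
\varphi_\Lambda\geq\frac mr\psi-c\geq\psi-c .
\]
In particular \(\sup\varphi_\Lambda\geq-c\). The supremum is attained at a component of the special fibre of \(\cX_O\), so \eqref{eq:A} gives \(\sup\varphi_\Lambda\leq c\). Rescaling \(\Lambda\) to be primitive therefore changes \(\varphi_\Lambda\) by at most \(c\).

Now \(-E(\varphi_\Lambda)\leq J(\psi)+c\). By Lemma \ref{lem:res}(ii), the base ideal of \(\Lambda\) contains some \(\varpi\in O\) with \(v(\varpi)\leq(n+1)Vr^{n+1}J(\psi)+c\). Replacing \(\Lambda\) by \(\Lambda+\varpi\Lambda_r\) leaves \(\varphi_\Lambda\) unchanged and gives the last bound.
\end{proof}

\subsection{Coercivity of the shifted \(K\)-energy}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let \(q_0<\sigma\). We prove \(M+sJ\geq q_0J-c\) in both the arithmetic and the geometric case. The first case is (i), and the second contains (ii).

Choose \(q\in(q_0,\sigma)\), and then \(\beta\) by Proposition \ref{prop:quantized}. We shall choose \(m\), then \(\varepsilon\), then \(k\), all independently of \(\fp\), \(K\) and the model. Below, \(C\) depends only on \(n,a,m_0,q_0,q\) and \(\beta\).

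By base change we may assume that the model is reduced, and that all rational numbers we need lie in \(v(K^\times)\). Normalize \(\sup\psi=0\), and put \(j=J(\psi)=-E(\psi)\) and \(H=H(\psi)\). Then
\[
M(\psi)+sJ(\psi)=H+R(\psi).
\]
If this is at least \(q_0j\), we are done. Otherwise Lemma \ref{lem:energy} gives \(H\leq Cj\).

Take \(\Lambda=g\Lambda_r\) and \(\varphi=\varphi_g\) from Proposition \ref{prop:approx}. Set \(\psi':=\psi-c\), with \(c\) chosen so that \(\psi'\leq\varphi\leq0\). Then \(\mu_{\psi'}=\mu_\psi\), and
\[
\delta:=\int(\varphi-\psi')\,d\mu_\psi\leq\frac{m_0(n+1)j+H}{r}+c\leq\frac{Cj}{m}+c .
\]
Apply Lemma \ref{lem:energy} to \(\psi'\leq\varphi\), together with the inequality \(2\sqrt{xy}\leq m^{1/2}x+m^{-1/2}y\). This yields
\begin{equation}\label{eq:close}
\delta+|E(\varphi)+j|+|R(\varphi)-R(\psi)|\leq Cm^{-1/2}j+c .
\end{equation}

Let \(\Gamma\) be the lattice of Proposition \ref{prop:partition}, and put \(\chi=\varphi_\Gamma\). We have \(f_i\geq-\|\Lambda\|/r-c\) for all \(i\). By \eqref{eq:A}, \(f_i\leq c\) at the components of the special fibre of \(\cX_O\). Hence \(\|\Gamma\|/k\leq\|\Lambda\|+c\). Also \(v(\det g)\leq h^0(rL)\|\Lambda\|\). Propositions \ref{prop:chow}, \ref{prop:partition} and \ref{prop:approx} now give, for \(k\) large in terms of \(m\) and \(\varepsilon\),
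\begin{equation}\label{eq:lower}
E(\chi)\geq\Phi(\varphi)-\varepsilon B_mj-c,\qquad B_m:=(h^0(rL)+1)(n+1)Vr^{n+1}.
\end{equation}
On the other hand, \(\chi\leq\varphi+A/\beta\) on the support of \(\mu_\psi\). By Lemma \ref{lem:energy},
\begin{equation}\label{eq:upper}
E(\chi)\leq E(\psi')+\delta+H/\beta\leq E(\varphi)+\delta+H/\beta .
\end{equation}
Comparing \eqref{eq:lower} with \eqref{eq:upper} and recalling the definition of \(\Phi\), we obtain
\[
H+R(\varphi)+qE(\varphi)\geq-\beta\delta-\beta\varepsilon B_mj-c .
\]
Together with \eqref{eq:close}, this gives
\[
H+R(\psi)\geq\bigl(q-Cm^{-1/2}-\beta\varepsilon B_m\bigr)j-c .
\]
Choose \(m\) with \(Cm^{-1/2}\leq(q-q_0)/2\), then \(\varepsilon\) with \(\beta\varepsilon B_m\leq(q-q_0)/2\), and finally \(k\). The theorem follows.
\end{proof}

\subsection{Comparison of the thresholds}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
Theorem \ref{thm:main} gives \(\sigma_\fp\geq\sigma\) and \(\liminf_\fp\sigma(X_\fp,L_\fp)\geq\sigma\). For the reverse inequalities, let \(\cT\) be a normal ample test configuration with \(J(\cT)>0\). Spreading out and specializing, we may assume that it is defined over a number field. Almost all of its reductions are normal test configurations with the same intersection numbers. Hence \(\limsup_\fp\sigma(X_\fp,L_\fp)\leq\sigma\).

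Now fix \(\fp\). For a suitable \(k\), the configuration \(\cT\) is induced by a one-parameter subgroup \(g(t)\) acting on \(H^0(X,kL)\), where a section of weight \(\lambda\) is multiplied by \(t^{-\lambda}\). Let \(t=p^e\), with \(e\to\infty\). Let \(\mathcal Z_e\) be the closure of \(X_K\) in the projective space of the lattice \(g(t)\Lambda_k\). Its normalization is a model with function \(\psi_e=\varphi_{g(t)}\).

Let \(P_e(i)\) be minus the valuation of the determinant of \(H^0(\mathcal Z_e,\cO(i))\) relative to \(\Lambda_{ik}\). There is \(i_0\), depending only on \(k\) and the Hilbert polynomials involved, such that for \(i\geq i_0\) this lattice is the image of \(\mathrm{Sym}^i(g(t)\Lambda_k)\), and \(P_e(i)\) is a polynomial in \(i\) of degree at most \(n+1\) \cite{KM76}. For fixed \(i\), the Pl\"ucker coordinates give \(P_e(i)=e\,P(i)+O(1)\), where \(P\) is the weight polynomial of \(\cT\). By interpolation at \(n+2\) values, \(P_e/e\to P\) coefficientwise.

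Passing to the normalization enlarges \(H^0(\mathcal Z_e,\cO(i))\) by a module of length \(O(i^n)\). The two-term asymptotic Riemann--Roch formula for normal models, as in \cite{BHJ17,Oda18}, therefore gives
\[
P_e(i)=\frac{V}{n!}\Bigl(E(\psi_e)(ik)^{n+1}-\tfrac12\bigl(H(\psi_e)+R(\psi_e)-H(0)+b_e\bigr)(ik)^n\Bigr)+O(i^{n-1})
\]
with \(b_e\geq0\). For the normal configuration \(\cT\), the same formula expresses \(P\) without the terms \(H(0)\) and \(b_e\). Also, \(\sup\psi_e/e\) tends to the largest weight divided by \(k\). It follows that
\[
\lim_{e\to\infty}\frac{J(\psi_e)}e=J(\cT),\qquad \limsup_{e\to\infty}\frac{M(\psi_e)}e\leq\DF(\cT).
\]
Thus \(\sigma_\fp\leq s+\DF(\cT)/J(\cT)\). Taking the infimum over \(\cT\) finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The condition \(\sigma>s\) is uniform \(K\)-stability. It is equivalent to the existence of a cscK metric together with the finiteness of \(\Aut(X,L)\) \cite{BDL20,CC21,Tru26}. For \(s>0\), the condition \(\sigma>0\) is equivalent to the existence of a PSC K\"ahler metric \cite[Corollary 1.3]{Sha26}. So (i) and (iii) follow from Theorem \ref{thm:threshold}.

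For (ii), choose \(q\in(s,\sigma)\). The change-of-metric formula gives
\[
h_K=h_0+\frac1{[F':\Q]}\Bigl(\sum_{\mathfrak P}[F'_{\mathfrak P}:\Q_p]\,(\log p)\,M_{\mathfrak P}+\frac12\sum_{\iota:F'\to\C}M_\iota\Bigr),
\]
where \(h_0\) depends only on the reference data. The threshold \(\sigma\) is algebraic, so it is the same for all complex embeddings. By Proposition \ref{prop:quantized}, the \(M_\iota\) have a common lower bound. By Theorem \ref{thm:main}, \(M_{\mathfrak P}\geq-c_\fp\) for \(\mathfrak P\) above \(\fp\). Hence the contribution of the finite places is at least
\[
-\frac1{[F:\Q]}\sum_\fp[F_\fp:\Q_p]\,(\log p)\,c_\fp ,
\]
which is a finite sum independent of \(F'\). This proves the lower bound for \(h_K\).

For almost all \(\fp\), Theorem \ref{thm:main} gives \(\DF\geq(q-s)J\) on the reduction and \(M\geq(q-s)J\) on models. The smooth model has \(M=0\), so it is a minimizer. Any other minimizer has \(J=0\). Normalizing \(\sup\psi=0\) and writing \(\psi=\varphi_\Lambda\), Lemma \ref{lem:res}(ii) shows that the base ideal of \(\Lambda\) is trivial. Thus \(\psi=0\), and the associated ample model is the smooth one.
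\end{proof}

\begin{thebibliography}{BMP+23}

\bibitem[AB24]{AB24} R. Andreasson and R. J. Berman, \emph{Sharp bounds on the height of K-semistable Fano varieties I, the toric case}, Compos. Math. 160 (2024).

\bibitem[Ber18]{Ber18} R. J. Berman, \emph{K\"ahler--Einstein metrics, canonical random point processes and birational geometry}, Proc. Sympos. Pure Math. 97.1 (2018).

\bibitem[BBJ21]{BBJ21} R. J. Berman, S. Boucksom and M. Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. 34 (2021).

\bibitem[BDL20]{BDL20} R. J. Berman, T. Darvas and C. H. Lu, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[Bha20]{Bha20} B. Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BMP+23]{BMP23} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, \emph{Globally \(+\)-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES 138 (2023).

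\bibitem[BL22]{BL22} H. Blum and Y. Liu, \emph{Openness of uniform K-stability in families of \(\Q\)-Fano varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[BX19]{BX19} H. Blum and C. Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. 190 (2019).

\bibitem[BG06]{BG06} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge Univ. Press, 2006.

\bibitem[BLR95]{BLR95} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{Formal and rigid geometry IV. The reduced fibre theorem}, Invent. Math. 119 (1995).

\bibitem[BGS94]{BGS94} J.-B. Bost, H. Gillet and C. Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. 7 (1994).

\bibitem[BE21]{BE21} S. Boucksom and D. Eriksson, \emph{Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry}, Adv. Math. 378 (2021).

\bibitem[BHJ17]{BHJ17} S. Boucksom, T. Hisamoto and M. Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).

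\bibitem[BJ25]{BJ25} S. Boucksom and M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.

\bibitem[CC21]{CC21} X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (II): existence results}, J. Amer. Math. Soc. 34 (2021).

\bibitem[DZ25]{DZ25} T. Darvas and K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, arXiv:2509.15173.

\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[Der25]{Der25} R. Dervan, \emph{The constant scalar curvature K\"ahler condition is very general}, arXiv:2504.15195.

\bibitem[DR24]{DR24} R. Dervan and R. Reboulet, \emph{Arcs, stability of pairs and the Mabuchi functional}, arXiv:2409.13617.

\bibitem[Don05]{Don05} S. K. Donaldson, \emph{Lower bounds on the Calabi functional}, J. Differential Geom. 70 (2005).

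\bibitem[Fre26]{Fre26} G. Frey, \emph{A Yau--Tian--Donaldson correspondence for degenerations of Fano varieties}, arXiv:2610.39996.

\bibitem[HO22]{HO22} M. Hattori and Y. Odaka, \emph{Minimization of Arakelov K-energy for many cases}, preprint, 2022.

\bibitem[HH92]{HH92} M. Hochster and C. Huneke, \emph{Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. 135 (1992).

\bibitem[KM76]{KM76} F. Knudsen and D. Mumford, \emph{The projectivity of the moduli space of stable curves I}, Math. Scand. 39 (1976).

\bibitem[Li22]{Li22} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[Oda18]{Oda18} Y. Odaka, \emph{Canonical K\"ahler metrics and arithmetics: generalizing Faltings heights}, Kyoto J. Math. 58 (2018).

\bibitem[Sha26]{Sha26} Z. Sha, \emph{Positive scalar curvature K\"ahler metrics and shifted \(K\)-stability}, arXiv:2608.20030.

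\bibitem[Tru26]{Tru26} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, with an appendix by S. Boucksom, arXiv:2605.30063.

\bibitem[YZ17]{YZ17} X. Yuan and S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017).

\bibitem[Zel98]{Zel98} S. Zelditch, \emph{Szeg\H{o} kernels and a theorem of Tian}, Int. Math. Res. Not. (1998).

\bibitem[Zha24]{Zha24} K. Zhang, \emph{A quantization proof of the uniform Yau--Tian--Donaldson conjecture}, J. Eur. Math. Soc. 26 (2024).

\end{thebibliography}

\end{document}
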